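\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\kk{\Bbbk}
\def\LL{\mathscr L}
\def\DD{\mathscr D}
\def\KK{\mathscr K}
\def\OO{\mathscr O}
\def\QQ{\mathscr Q}
\def\TT{\mathscr T}
\def\bT{\overline{\mathscr T}}
\def\SD{\mathrm{SD}}
\def\Cob{\mathrm{Cob}}
\def\FM{\mathrm{FM}}
\def\Tot{\operatorname{Tot}}
\def\per{\operatorname{per}}
\def\supp{\operatorname{supp}}
\def\ev{\operatorname{ev}}
\def\Hom{\operatorname{Hom}}
\def\id{\mathrm{id}}
\def\pt{\mathrm{pt}}
\def\ep{\varepsilon}

\begin{document}

\title{Compactified string topology at the chain level via graph chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed, oriented Riemannian manifold of dimension at least two, we construct an action of the dg prop of Sullivan diagrams on a real chain model of the free loop space. This prop models the harmonic compactification of the moduli spaces of Riemann surfaces of all genera. The action is strictly compatible with gluing and does not increase length. Our model recovers Irie's chain level Batalin-Vilkovisky structure and the Goresky-Hingston coproduct. The proof has two ingredients: a strict Frobenius structure on ``graph chains'', and a theorem that Hochschild cochains of bounded perimeter compute loop homology for every fundamental group. We also show that, under a natural normalization, no such action exists in positive characteristic.
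\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, oriented Riemannian manifold of dimension $d$, and let $\LL$ be its free loop space. Three known facts form the background of this paper.
\begin{enumerate}
\item[(a):] $H_{*+d}(\LL)$ is a Batalin-Vilkovisky (BV) algebra \cite{CS}, and $H_*(\LL,M)$ has a coproduct of degree $1-d$ \cite{Su,GH}.
\item[(b):] Over $\R$, the BV structure comes from an action of a chain model of the framed little disks operad on a complex filtered by length. This is the main theorem of Irie \cite{Ir}.
\item[(c):] The dg prop of Sullivan diagrams acts on the Hochschild complex of any strict symmetric Frobenius algebra \cite{TZ,Ka,WW}.
\end{enumerate}
The operad in (b) accounts for surfaces of genus zero with one output. The prop in (c) accounts for all genera, for any number of outputs, and for degenerate surfaces. The last point matters, since the coproduct in (a) corresponds to a path between two degenerate surfaces. Sullivan \cite{Su} proposed that compactified moduli spaces should act on chains of $\LL$. In this paper we extend (b) to an action of the whole prop in (c), for $d\ge2$.

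One would like to apply (c) to the de Rham algebra of $M$, and there are two obstacles. First, this algebra is not a Frobenius algebra: its copairing would be the current of the diagonal, which cannot be multiplied by itself. Second, its Hochschild complex does not compute $H_*(\LL)$ for general $\pi_1(M)$, and it does not see lengths.

To remove the first obstacle, we adjoin to differential forms a formal diagonal class and a formal homotopy from it to a Thom form. Configuration space integrals assign numbers to closed expressions in these symbols. Dividing by everything that these numbers do not detect, we obtain the complex of \emph{graph chains}. It has strict Frobenius operations, a notion of support, and the correct homology on every open set.

To remove the second obstacle, we regard a Hochschild $k$-cochain as a current on the space $M^{k+1}$ of polygons, and require that the perimeter be bounded on its support, uniformly in $k$. With this one condition the Hochschild complex computes $H_*(\LL)$, together with the length filtration, for every $M$.

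Section 2 contains known material. Section 3 states the results and compares them with earlier work. The proofs occupy Sections 4--8.

\section{Preliminaries}

\subsection{Loops and polygons}
Coefficients are real unless stated otherwise. Complexes are graded homologically, an $r$-form has degree $-r$, and signs follow the Koszul rule. For a manifold $U$, let $\DD(U)$ be the complex of compactly supported currents, graded by dimension. By de Rham's theorem, smooth singular chains map quasi-isomorphically to $\DD(U)$. So do compactly supported smooth forms when $U$ is oriented.

Put $[k]=\{0,\dots,k\}$. For a multi-index $k=(k_1,\dots,k_p)$, put $[k]=\bigsqcup_i[k_i]$, $|k|=\sum_i k_i$ and $\Delta^k=\prod_i\Delta^{k_i}$. For a $p$-fold cosimplicial complex $E$, we write $\Tot E$ for the normalized total complex, formed with the \emph{product} over $k$. The functor $\Tot$ preserves levelwise quasi-isomorphisms (see \cite[Section 8.1]{Ir}).

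We take $\LL$ to consist of $H^1$-loops, so that length is continuous. By the usual smoothing arguments, the homology of open subsets of $\LL^{\times p}$ can be computed with smooth families of smooth loops. For $a\in(0,\infty]$, let $\LL^a_p\subset\LL^{\times p}$ consist of the tuples of total length less than $a$.

A point $(x_0,\dots,x_k)\in M^{[k]}$ is a \emph{polygon}, with perimeter $\sum_{i\in\Z/(k+1)}\operatorname{dist}(x_i,x_{i+1})$. Polygons form a cosimplicial space. The cofaces repeat a vertex or append $x_0$, and the codegeneracies forget a vertex other than $x_0$. None of these maps increases the perimeter. For a multi-index $k$, a point of $M^{[k]}$ is a $p$-tuple of polygons, and $\per$ denotes the sum of their perimeters.

For $x=(x_k)_k\in\Tot\DD(M^{[\bullet]})$, put
\begin{equation}\label{norm}
\|x\|:=\sup\{\per(y)\mid y\in\supp x_k\text{ for some }k\},\qquad \|0\|:=0.
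\end{equation}
Let $D^a(p)$ be the subcomplex $\{\|x\|<a\}$, and let $D(p):=D^\infty(p)$. Thus $D(1)$ consists of the normalized continuous Hochschild cochains of the de Rham algebra, with values in currents, that have bounded perimeter.

Given a smooth chain $\gamma:N\to\LL^a_p$, evaluation at the base points and at the marked points gives maps $N\times\Delta^k\to M^{[k]}$. The resulting currents form, with the usual signs, Chen's iterated integral $I(\gamma)\in D^a(p)$. The map $I$ is a chain map.

\subsection{Sullivan diagrams}
An \emph{open cobordism} from a finite set $S$ to a finite set $T$ is a compact oriented surface $\Sigma$, without closed components, with disjoint boundary intervals labelled by $S\sqcup T$. Let $\Cob_d$ be the graded linear symmetric monoidal category whose morphisms are spanned by homeomorphism classes of such $\Sigma$, equipped with a generator of the line $\det H_*(\Sigma,S;\Z)^{\otimes d}$. This line has degree $d\chi(\Sigma,S)$, and reversing the generator changes the sign. Disks with one input and with two or zero outputs make $k\mapsto[k]$ a multi-cosimplicial object of $\Cob_d$.

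Fix $p,q\ge0$ and $k=(k_1,\dots,k_p)$. Take $p$ annuli, and mark one boundary circle of the $i$-th annulus with intervals labelled cyclically by $[k_i]$. We call the arcs between consecutive intervals \emph{input arcs}. A \emph{Sullivan diagram} is an open cobordism $\Sigma$ from $[k]$ to $\{1,\dots,q\}$ with the following property. After $\Sigma$ is glued to the annuli, the boundary consists of the $p$ unmarked circles and of $q$ \emph{output circles}, each of which contains exactly one outgoing interval. The diagram is \emph{degenerate} if it factors through a codegeneracy.

The complex $\SD_d(p,q)$ is spanned by diagrams with generators as above, modulo degenerate diagrams. A diagram has degree $|k|+d\chi(\Sigma,[k])$, and the differential is the alternating sum of precompositions with cofaces. Up to the twist, this is the cellular chain complex of a space with cells $\Delta^k$, which models the harmonic compactification of moduli space \cite{EK}. These complexes form a dg prop $\SD_d$ \cite{WW}.

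Let $l=(l_1,\dots,l_q)$. Place $l_j$ new points on the input arcs of the $j$-th output circle, for each $j$, and attach a strip at each new point. This gives a cobordism
\begin{equation}\label{strips}
\Sigma'=\Sigma\sqcup\text{strips}:\ [k']\longrightarrow[l],\qquad |k'|=|k|+|l|,
\end{equation}
where the outputs are numbered along each output circle, starting from the outgoing interval of $\Sigma$. The finitely many placements index the top cells $\Delta^{k'}$ of a subdivision of $\Delta^k\times\Delta^l$. There is no placement if some output circle with $l_j>0$ contains no input arc.

\begin{thm}[{\cite[Sections 5, 6.3, 6.5]{WW}, \cite[Theorem C]{Wa}}]\label{ww}
Let $\Phi$ be a dg functor from $\Cob_d$ to chain complexes. For a diagram $\sigma$, put
\[
(\sigma x)_l:=\sum_{\text{placements}}\pm\,\Phi(\Sigma')(x_{k'}),
\]
with the orientation signs of the subdivision and the Koszul signs. This makes $p\mapsto\Tot\Phi([k_1]\sqcup\dots\sqcup[k_p])$ a dg functor on $\SD_d$. It is lax symmetric monoidal if $\Phi$ is.
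\end{thm}

The references use Hochschild chains, so their inputs are our outputs. They prove the required identities for formal operations, that is, as identities between finite sums of cobordisms. Theorem \ref{ww} is the transposed statement.

We name three diagrams. The \emph{figure eight} in $\SD_d(2,1)$ is a disk from $[0]\sqcup[0]$ to one output. The \emph{rotation} in $\SD_d(1,1)$ has $k=1$; it caps off the input $0$ and joins the input $1$ to the output by a strip. The diagram $\nu\in\SD_d(1,2)$ has $k=1$ and is a single disk, on whose boundary inputs and outputs alternate.

\subsection{Irie's operad and the loop coproduct}
Irie \cite[Theorem 3.1, Proposition 3.3]{Ir} constructs a nonsymmetric cyclic dg operad $\OO_M$ with a multiplication and a unit. It consists of de Rham chains of loops with marked points, and it is filtered by length. A chain model of the framed little disks operad acts naturally on the normalized total complex of any such operad \cite{Ward}. For $\OO_M$, the filtered pieces have homology $H_{*+d}(\LL^a_1)$, and the action induces the Chas-Sullivan BV structure.

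The coproduct $H_*(\LL,M)\to H_{*+1-d}(\LL^{\times2},M\times\LL\cup\LL\times M)$ is defined as follows \cite{GH,HW}. The source is spanned by smooth families $\gamma:N\to\LL$, with $N$ a closed oriented manifold. Pull back a Thom form of the diagonal by $(n,s)\mapsto(\gamma_n(0),\gamma_n(s))$, and cap $N\times[0,1]$ with it. On its support, deform the loops so that $\gamma_n(0)=\gamma_n(s)$, and cut them at $s$. We disregard overall signs that depend only on degrees.

\section{Results and discussions}

\subsection{Summary of results}

\begin{thm}\label{main}
Let $M$ be a closed, oriented Riemannian manifold of dimension $d\ge2$. There are a lax symmetric monoidal dg functor $F$ from $\SD_d$ to real chain complexes, and filtrations of the $F(p)$ by subcomplexes $F^a(p)=\{\|x\|<a\}$ with $F^\infty(p)=F(p)$, such that the following hold.
\begin{enumerate}
\item[(i):] There are isomorphisms $H_*(F^a(p))\cong H_*(\LL^a_p)$ for $a\in(0,\infty]$, compatible with inclusions. The structure maps $F(p)\otimes F(q)\to F(p+q)$ are quasi-isomorphisms and induce the cross product.
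\item[(ii):] $\|\sigma x\|\le\|x\|$ for every $\sigma\in\SD_d(p,q)$, and $\|x\times y\|\le\|x\|+\|y\|$.
\item[(iii):] $F(1)_{*+d}$ is the bounded part of the normalized total complex of a filtered cyclic dg operad $\QQ_M$ with a multiplication and a unit. There are morphisms $\OO_M\to\KK_M\leftarrow\QQ_M$ of such operads, which induce filtered quasi-isomorphisms on the bounded parts of these complexes. The figure eight and the rotation induce the Chas-Sullivan product and BV operator.
\item[(iv):] The diagram $\nu$ induces the Goresky-Hingston coproduct on $H_*(\LL,M)$.
\end{enumerate}
\end{thm}

By (iii), the framed little disks algebra obtained from $\QQ_M$ is equivalent to Irie's at the chain level. Chains on the uncompactified moduli spaces map to $\SD_d$ \cite{WW}. So Theorem \ref{main} also gives a length-filtered topological conformal field theory of all genera, in the sense of \cite{Co}.

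The next result is used in the proof and holds in every dimension.

\begin{thm}\label{chen}
For any closed Riemannian manifold $M$, any $p$ and any $a\in(0,\infty]$, the iterated integral induces an isomorphism $H_*(\LL^a_p)\cong H_*(D^a(p))$.
\end{thm}

\begin{rem}
The bound on the perimeter cannot be dropped. The de Rham algebras of $\R P^3$ and $S^3$ are quasi-isomorphic, while their loop spaces have two components and one component, respectively. Theorem \ref{chen} thus repairs the defect of the Hochschild complex discussed in \cite[Remark 2.4]{Ir}.
\end{rem}

It is natural to ask for Theorem \ref{main} over $\Z$. Let $\kk$ be a field of characteristic $\ell>0$, and let $c\in\SD_d(0,\ell)\otimes\kk$ be the sphere with $\ell$ outputs. It is fixed by the cyclic permutations of the outputs. The first real cohomology of this surface is the reduced regular representation $W$ of $\Z/\ell$. Let $\Delta:M\to\LL^{\times\ell}$ be the diagonal of constant loops. The Thom class recipe for string operations assigns to $c$ the equivariant class
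\[
c_M:=\Delta_*\bigl(e(W\otimes TM)\cap[M]\bigr)\in H^*\bigl(\Z/\ell;\,C_*(\LL^{\times\ell};\kk)\bigr),
\]
where $e$ is the equivariant Euler class.

\begin{thm}\label{charp}
Let $M$ be closed, connected and oriented, with $d\ge1$. Let $F$ be a lax symmetric monoidal dg functor from $\SD_d\otimes\kk$ to complexes over $\kk$, whose structure maps are quasi-isomorphisms. Suppose that an isomorphism $H_*(F(1))\cong H_*(\LL;\kk)$ takes the figure eight to the loop product. Then it does not take the equivariant class of $c$ to $\pm c_M$.
\end{thm}

Reduction modulo $\ell$ then excludes an integral theory, on free abelian groups, with this normalization.

\subsection{Previous work}
Brav and Rozenblyum \cite{BR} construct the framed little disks structure with arbitrary coefficients. Bianchi \cite{Bi} constructs operations of all genera, over any commutative ring spectrum, for oriented Poincar\'e duality spaces. His theory is parametrized by uncompactified moduli spaces and is homotopy invariant, and he notes that it cannot recover the coproduct. Neither paper involves lengths.

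On the compactified side, Wahl and Westerland \cite{WW} obtain an unfiltered action of $\SD_d$ in characteristic zero for \emph{simply connected} $M$, from a finite-dimensional Frobenius model. For general $M$, Drummond-Cole, Poirier and Rounds \cite{DPR} define chain operations from a space of string diagrams, but they defer compatibility with composition. Naef and Willwacher \cite{NW1}, and Cieliebak and Volkov \cite{CV}, relate the string bracket and cobracket to configuration space integrals; their models compute loop homology when $M$ is simply connected. Naef and Willwacher \cite{NW2} also construct homotopy Frobenius structures on the cohomology of parallelized manifolds. Local homotopy Frobenius structures were studied by Johnson-Freyd \cite{JF}.

Several of our tools are borrowed. The vanishing arguments in Section 4 are due to Kontsevich \cite{Ko1,Ko2}; see \cite{BC} for curved manifolds. Graph chains are close relatives of the graph models of Campos-Willwacher \cite{CW} and Idrissi \cite{Id}. The quotient in Section 5 is the universal construction of \cite{BHMV}. For simply connected $M$, the unbounded analogue of Theorem \ref{chen} goes back to Chen and Jones \cite{Ch,Jo}. Wang \cite{Wang} removes simple connectivity in a different way, using the fundamental groupoid.

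\subsection{What remains open}
Theorem \ref{main} does not cover the circle. For $d=1$, Proposition \ref{stokes} below fails for a triple edge, in line with the obstruction in \cite{JF}. We do not know whether some other construction works there. We also do not compare our higher genus operations with those of \cite{Bi,DPR}.

\subsection{Plan of proofs}
Section 4 evaluates closed graphs and proves a Stokes formula. Section 5 defines graph chains and computes their homology. Section 6 proves Theorem \ref{chen} and is independent of Sections 4 and 5. Section 7 assembles Theorem \ref{main}, and Section 8 proves Theorem \ref{charp}. In Sections 4, 5 and 7 we assume $d\ge2$.

\section{Integrals of graphs}

\subsection{The propagator}
For a finite set $V$, let $\Omega(V)$ be the algebra of forms on $M^V$. For $v\in V$, let $\int_v$ denote integration over the variable $x_v$. These operators have degree $d$ and graded commute. Let $\mathfrak o(V)$ be the line of degree $d|V|$ spanned by their formal product, and write $\int_V$ for a generator obtained by ordering $V$.

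Let $\delta$ be the current of the diagonal, normalized by $\int_v\delta(v,w)\alpha(v)=\alpha(w)$. Then $\delta(w,v)=(-1)^d\delta(v,w)$.

Choose a global angular form $\eta$ on the unit sphere bundle of $M$. This is a $(d-1)$-form with fiber integral $1$ whose differential is pulled back from $M$. By averaging, we arrange that the antipodal map multiplies $\eta$ by $(-1)^d$. For $d=2$, we take $\eta$ to be the Levi-Civita connection form divided by $2\pi$.

Identify a neighborhood of the diagonal with a disk bundle by $(x,u)\mapsto(\exp_xu,\exp_x(-u))$. Let $P$ be $\pm\eta$ times a radial cutoff function equal to $1$ near $u=0$. Then $P$ is smooth on the real blow-up of $M\times M$ along the diagonal, and $\theta:=-dP$ extends to a smooth form on $M\times M$. We choose the sign so that, as currents,
\begin{equation}\label{prop}
dP=\delta-\theta .
\end{equation}
Interchanging the two points multiplies $P$ and $\theta$ by $(-1)^d$. Let $e$ be the restriction of $\theta$ to the diagonal. It is an Euler form, and $e=0$ if $d$ is odd.

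\subsection{The functional $Z$}
Let $G(V)$ be the graded commutative $\Omega(V)$-algebra generated by symbols $P_{vw}$ of degree $1-d$ and $\delta_{vw}$ of degree $-d$, for $v,w\in V$. The only relations are
\[
P_{wv}=(-1)^dP_{vw},\qquad \delta_{wv}=(-1)^d\delta_{vw},\qquad P_{vv}=0,\qquad\delta_{vv}=e(v).
\]
Extend the exterior derivative by $\partial P_{vw}=\delta_{vw}-\theta(v,w)$ and $\partial\delta_{vw}=0$. This respects the relations because $\theta(v,v)=e(v)$. Substitution of variables makes $G$ a covariant functor from finite sets to dg algebras. We draw a product of symbols as a graph on $V$.

We use the following facts about the compactified configuration space $\FM_V$ of $M$ \cite{AS,Si}. It is a compact manifold with corners. It maps smoothly to $M^V$ and to the blow-up associated with each pair of points, and each projection $\FM_V\to M$ is a smooth fiber bundle. Its open faces of codimension one are indexed by the subsets $A\subset V$ with $|A|\ge2$. The face of $A$ fibers over the configuration space of $V/A$. Its fiber is the space of injections $A\to T_xM$ modulo translations and positive dilations, where $x$ is the collision point.

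Suppose that $x\in G(V)$ contains no symbol $\delta$. Substituting $P(v,w)$ for $P_{vw}$ gives a smooth form $\hat x$ on $\FM_V$. We define $Z(\int_Vx)$ to be its integral.

\begin{lem}\label{Z}
$Z$ extends uniquely to linear maps $\mathfrak o(V)\otimes G(V)\to\R$ such that, for $v\ne w$,
\begin{equation}\label{contract}
Z\Bigl(\int_{V\setminus v}\int_v\delta_{vw}\,x\Bigr)=Z\Bigl(\int_{V\setminus v}x|_{v=w}\Bigr).
\end{equation}
\end{lem}
\begin{proof}
Given a monomial, apply \eqref{contract} along a spanning forest of the graph formed by its $\delta$-edges. Each component of this graph becomes one vertex. The remaining $\delta$-edges become $e^b$ at that vertex, where $b$ is the first Betti number of the component. We must show that the result does not depend on choices.

For even $d$ this is clear, since no signs occur. For odd $d$ the result is zero unless the $\delta$-edges already form a forest. In that case only the sign could depend on the order of contraction. It does not, because for smooth $x$ the rule \eqref{contract} is a true identity for a transverse product of diagonal currents.
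\end{proof}

\begin{lem}\label{fubini}
Let $m'$ and $m''$ be products of symbols on subsets $V'$ and $V''$, with $V=V'\cup V''$. The following replacements do not change $Z$.
\begin{enumerate}
\item[(i):] If $V'\cap V''=\emptyset$ and $\omega\in\Omega(V)$, one may replace $\int_{V''}\omega m''$ in $\int_{V'}\int_{V''}\omega m''m'$ by a smooth form on $M^{V'}$, which is independent of $m'$. This replacement is $\Omega(V')$-linear in $\omega$.
\item[(ii):] If $V'\cap V''=\{v\}$, $\omega''\in\Omega(V'')$ and $x'\in G(V')$, one may replace $\int_{V''\setminus v}\omega''m''$ in $\int_{V'}\int_{V''\setminus v}\omega''m''x'$ by a smooth form in $x_v$. This form is independent of $V'$ and $x'$, and depends continuously on $\omega''$.
\item[(iii):] If a form $\alpha$ on $M\times M$ vanishes near the diagonal, one may replace a factor $\alpha(v,w)P_{vw}$ by the smooth form $(\alpha P)(v,w)$.
\end{enumerate}
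\end{lem}
\begin{proof}
First remove the $\delta$-edges by \eqref{contract}. Then (i) and (ii) are Fubini's theorem, and the smooth forms are the fiber integrals along $M^{V'}\times\FM_{V''}\to M^{V'}$ and $\FM_{V''}\to M$. In (iii), both factors become zero if $v$ and $w$ get identified. Otherwise they give the same integrand.
\end{proof}

\subsection{The Stokes formula}
Let $\Gamma$ be a graph without loops on a set $A$ of $m\ge2$ vertices. Consider the bundle over $M$ whose fiber at $x$ is the space of injections $A\to T_xM$ modulo translations and positive dilations. The fiber has dimension $dm-d-1$. For an edge $vw$, let $\eta_{vw}$ be the pullback of $\eta$ by the direction of $x_v-x_w$. Let $\beta_\Gamma$ be the fiber integral of the product of these forms. It is a smooth form on $M$.

\begin{lem}\label{hidden}
$\beta_\Gamma=0$ unless $m=2$ and $\Gamma$ has exactly one edge.
\end{lem}
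\begin{proof}
If there is no edge, then $\beta_\Gamma=0$ because the fiber has positive dimension.

Suppose that $m\ge3$ and that some vertex $v$ has valence at most one. Let $u$ be its neighbor, or any other vertex if it has none. Moving $x_v$ along the ray from $x_u$ defines a vertical vector field. It vanishes nowhere, since at least two points stay fixed. Its contraction with the integrand is zero, so $\beta_\Gamma=0$.

Suppose that $v$ has valence two, with neighbors $u$ and $u'$, which may be equal. The involution $x_v\mapsto x_u+x_{u'}-x_v$ is defined almost everywhere and multiplies the fiber orientation by $(-1)^d$. It takes $\eta_{vu}\eta_{vu'}$ to $\eta_{u'v}\eta_{uv}=(-1)^{d-1}\eta_{vu}\eta_{vu'}$. Hence $\beta_\Gamma=-\beta_\Gamma$.

It remains to treat graphs with all valences at least three. If $d\ge3$, then $\beta_\Gamma$ is a form of degree at least
\[
\tfrac32m(d-1)-(dm-d-1)=\tfrac12m(d-3)+d+1>d,
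\]
so it vanishes.

If $d=2$, then $\eta_{vw}^2=0$, so we may assume $m\ge3$. Near a given $x\in M$, choose an orthonormal frame whose connection form vanishes at $x$. Over $x$, the form $2\pi\eta_{vw}$ is then $d\arg(x_v-x_w)$. By \cite[Lemma 6.6]{Ko2}, for $m\ge3$ the integral of any product of $2m-3$ such forms over the space of $m$ points in $\mathbb C$, modulo translations and positive dilations, is zero.
\end{proof}

\begin{prop}\label{stokes}
$Z\circ\partial=0$.
\end{prop}
\begin{proof}
Substitution commutes with $\partial$. By \eqref{contract}, it therefore suffices to treat a monomial $x$ without $\delta$-edges. Then $\partial x=y+y'$, where $y'$ collects the terms in which one $P_{vw}$ has become $\delta_{vw}$, and $\hat y=d\hat x$. By Stokes' theorem, $Z(\int_Vy)$ is the sum of the integrals of $\hat x$ over the faces of $\FM_V$.

On the face of $A$, all factors of $\hat x$ other than the edges inside $A$ are pulled back from the base. By Lemma \ref{hidden}, only faces $A=\{v,w\}$ with exactly one edge between $v$ and $w$ contribute. The same pairs are the only ones contributing to $Z(\int_Vy')$, because a parallel edge becomes $P_{ww}=0$.

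For such a pair, both contributions are, up to sign, the integral over $\FM_{V\setminus v}$ of the remaining factors with $v=w$. The relative sign is local, so it can be read off near a point where only $x_v$ and $x_w$ coincide. There all the other factors are smooth on $M^V$, and the two contributions cancel by \eqref{prop}.
\end{proof}

\section{Graph chains}

\subsection{The category $\bT$}
We define a dg symmetric monoidal category $\TT$ whose objects are finite sets. The complex $\TT(S,T)$ is spanned by triples
\[
\Bigl(I,\ t,\ \int_Ix\Bigr),\qquad t:T\to S\sqcup I,\qquad \int_Ix\in\mathfrak o(I)\otimes G(S\sqcup I),
\]
which are linear in the last entry and taken up to renaming the finite set $I$. One should think of this triple as the following operation on a chain in $M^S$: multiply it by $M^I$, cap with $x$, and push forward to $M^T$.

Given also $(I',t',\int_{I'}x'):T\to U$, put $\tilde t=t\sqcup\id:T\sqcup I'\to S\sqcup I\sqcup I'$. The composite is
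\[
\Bigl(I\sqcup I',\ \tilde t\circ t',\ \Bigl(\int_{I'}\tilde t_*x'\Bigr)\cdot\Bigl(\int_Ix\Bigr)\Bigr),
\]
where the symbols $\int_v$ are multiplied as graded commuting variables. The tensor product is disjoint union. The axioms follow from the functoriality and graded commutativity of $G$. By Proposition \ref{stokes}, $Z:\TT(\emptyset,\emptyset)\to\R$ is a chain map.

Call $f\in\TT(S,T)$ \emph{negligible} if $Z(y\circ(f\otimes\id_U)\circ z)=0$ for all $U$, all $z:\emptyset\to S\sqcup U$ and all $y:T\sqcup U\to\emptyset$. Negligible morphisms form a tensor ideal, which is closed under $\partial$ because $Z\circ\partial=0$. Let $\bT$ be the quotient category. We define the complex of \emph{graph chains} on $M^S$ by
\[
C(S):=\bT(\emptyset,S).
\]
This is a lax symmetric monoidal dg functor of $S$.

There are two evident chain maps,
\[
\mathfrak o(S)\otimes\Omega(S)\xrightarrow{\ j\ }C(S)\xrightarrow{\ \ev\ }\DD(M^S).
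\]
The map $j$ uses $I=S$ and $t=\id$. The current $\ev(z)$ takes a form $\alpha$ to the value of $Z$ on $\alpha z$, after the outputs are forgotten. The composite $\ev\circ j$ is the usual inclusion of smooth forms in currents, so $j$ is injective. The map $\ev$ commutes with multiplication by forms, with external products, and with pushforward along the maps $M^S\to M^T$ induced by maps $T\to S$.

By Lemma \ref{fubini} (i) and (ii), $j$ is also surjective when $S$ has at most one element. Hence
\begin{equation}\label{one}
C(\emptyset)=\R,\qquad C(\pt)=\mathfrak o(\pt)\otimes\Omega(M).
\end{equation}

\subsection{The action of cobordisms}
Let $\Gamma$ be a finite graph with vertex set $S\sqcup I$, and let $t:T\to S\sqcup I$ be a map. The cellular chains of $(\Gamma,S)$ have one generator for each element of $I$ and one for each oriented edge. So a generator of $\det H_*(\Gamma,S)^{\otimes d}$ determines a morphism
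\begin{equation}\label{graph}
\Bigl(I,\ t,\ \int_I\prod_{\text{edges }vw}\delta_{vw}\Bigr)
\end{equation}
of degree $d\chi(\Gamma,S)$. Gluing of graphs corresponds to composition.

\begin{prop}\label{frob}
Replace each open cobordism by a graph that is homotopy equivalent to it relative to its inputs. This defines a symmetric monoidal functor $\Cob_d\to\bT$.
\end{prop}
\begin{proof}
By \eqref{contract}, the class of \eqref{graph} in $\bT$ does not change when we collapse an edge joining a vertex of $I$ to a different vertex. By such collapses and their inverses, we first make every point of $S$ a leaf. We then reduce each component to one central vertex, with some loops and with one edge to each of its points in $S$.

The morphism therefore depends only on the partition of $S\sqcup T$ into components, on the Betti numbers of the components, and on the generator. For even $d$ the generator is canonical. For odd $d$ the morphism is zero unless all components are contractible, and then the identification of determinant lines between the graph and the surface is canonical. So the assignment is well defined. It respects gluing and disjoint union.
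\end{proof}

\subsection{Supports}
The complex $C(S)$ is a module over $\Omega(S)$. Define $\supp z\subset M^S$ to be the complement of the union of the open sets $O$ such that $uz=0$ for all $u\in C_c^\infty(O)$. A partition of unity shows that $\alpha z=0$ whenever the form $\alpha$ vanishes near $\supp z$. In particular $uz=z$ if $u=1$ near $\supp z$. It follows that $\partial$ and $\ev$ do not increase supports, and that $\supp(z\times z')\subset\supp z\times\supp z'$. For an open set $U\subset M^S$, let $C(S;U)$ be the subcomplex of graph chains supported in $U$.

\begin{lem}\label{support}
Let $f=(I,t,\int_I\omega m)$, where $\omega$ is a form and $m$ is a product of symbols. Let $Y\subset M^{S\sqcup I}$ consist of the points $y\in\supp\omega$ such that $y_v=y_w$ for every factor $\delta_{vw}$ of $m$. Then
\[
\supp(f\circ z)\subset\{y\circ t\mid y\in Y,\ y|_S\in\supp z\}.
\]
\end{lem}
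\begin{proof}
Let $u$ be a function on $M^T$ supported outside the compact set on the right. The set $\{y|_S\mid y\in Y,\ y\circ t\in\supp u\}$ is compact and disjoint from $\supp z$. Choose a function $u'$ that vanishes on this set and equals $1$ near $\supp z$. Then the form in $u\circ f\circ u'$ vanishes along the locus defined by the $\delta$-edges. By \eqref{contract}, this morphism is negligible. Hence $u\circ f\circ z=u\circ f\circ u'\circ z=0$.
\end{proof}

\subsection{The homology of graph chains}
Let $\chi$ be a function on $M\times M$ that equals $1$ near the diagonal and is supported where the distance is less than $\ep$. Put $\theta':=\chi\theta-d\chi\wedge P$. This is a smooth Thom form. By \eqref{contract} and Lemma \ref{fubini} (iii), we have in $\bT$
\begin{equation}\label{cut}
\partial\bigl(\chi(v,w)P_{vw}\bigr)=\delta_{vw}-\theta'(v,w).
\end{equation}
Define endomorphisms of $\pt$, with input $w$ and output $v$, by
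\[
h:=(-1)^d\int_v\chi(v,w)P_{vw},\qquad s:=\int_v\theta'(v,w).
\]
Then $\partial h=\id-s$.

\begin{prop}\label{local}
For every open $U\subset M^S$, the map $\ev:C(S;U)\to\DD(U)$ is a quasi-isomorphism.
\end{prop}
\begin{proof}
On forms with compact support in $U$, the composite $\ev\circ j$ is a quasi-isomorphism. So it suffices to show that every cycle $z\in C(S;U)$ is homologous to the image of such a form. Order $S$ and put
\[
H:=\sum_i s^{\otimes(i-1)}\otimes h\otimes\id^{\otimes(|S|-i)},\qquad\text{so that}\qquad\partial H=\id-s^{\otimes S}.
\]
By Lemma \ref{support}, $H$ and $s^{\otimes S}$ move supports by at most $\ep$ in each variable. For small $\ep$, the cycle $z$ is therefore homologous in $C(S;U)$ to $s^{\otimes S}z$.

In $s^{\otimes S}z$ the outputs sit at new vertices. No symbol joins these to the old vertices, and this remains true after composing with any $y:S\to\emptyset$. By Lemma \ref{fubini} (i), we may integrate out the old vertices, so $s^{\otimes S}z=j(\beta)$ for a smooth form $\beta$. This form is closed and supported in $U$, because $\ev\circ j$ is the inclusion.
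\end{proof}

\section{Polygons of bounded perimeter}

In this section $M$ is any closed Riemannian manifold, with injectivity radius $r$, and $C_*$ denotes singular chains with any coefficients. Let $B\subset[0,\infty)^p$ be a bounded open set that is closed under decreasing coordinates. Define $\LL_B\subset\LL^{\times p}$ and $X_B(k)\subset M^{[k]}$ by requiring that the vector of lengths, respectively of perimeters, lie in $B$.

\begin{prop}\label{cube}
The evaluation maps $\LL_B\times\Delta^k\to X_B(k)$ induce a quasi-isomorphism
\[
\Tot C_*(\LL_B\times\Delta^\bullet)\longrightarrow\Tot C_*(X_B(\bullet)).
\]
\end{prop}
\begin{proof}
First let $p=1$ and $B=[0,a)$. Fix $n$ with $(n+1)r\ge a$. A \emph{jump} is a pair of points of $M$, and its length is their distance.

For $T\subset[n]$, let $Y_T$ be the space of tuples $(z_0,\dots,z_n)$ with the following properties. The entry $z_i$ is a jump if $i\in T$, and an $H^1$-path on $[0,1]$ if $i\notin T$. Each entry ends where the next one starts, cyclically. The total length is less than $a$. Replacing paths by their endpoints makes $T\mapsto Y_T$ a cubical diagram.

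\textbf{Step 1.} We show that $C_*(Y_\emptyset)\to\operatorname{holim}_{T\ne\emptyset}C_*(Y_T)$ is a quasi-isomorphism. Equivalently, the total complex of the cube is acyclic.

For a nonempty $J\subset[n]$, let $Y^J_T\subset Y_T$ be the open set where $z_i$ has length less than $r$ for all $i\in J$. For fixed $J$, these sets form a subcube. By the choice of $n$, the sets $Y_T^{\{i\}}$ cover $Y_T$.

If $i\in J\setminus T$, then $Y^J_T\to Y^J_{T\cup\{i\}}$ is a homotopy equivalence. Indeed, minimal geodesics give a section. To deform onto this section, replace $z_i|_{[0,\tau]}$ by the minimal geodesic with the same endpoints, for $0\le\tau\le1$. This does not increase length. So each subcube has acyclic total complex, and the Mayer-Vietoris sequence proves the claim.

\textbf{Step 2.} For $T\ne\emptyset$, let $X_T\subset Y_T$ be the subspace where all paths are constant. The starting points of the jumps identify $X_T$ with $X_B(|T|-1)$. Under this identification, the maps of the cube are the cofaces.

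The inclusion $X_T\subset Y_T$ is a homotopy equivalence. To see this, take a path $z_i$ such that all paths between it and the next jump are constant. Shrink $z_i$ to its starting point, dragging along those constant paths and the starting point of the jump. By the triangle inequality, the total length does not increase. Repeating this for all paths gives a deformation retraction.

\textbf{Step 3.} Let $\Delta^T$ be the face of $\Delta^n$ spanned by $T$. Cutting a loop into pieces whose durations are the barycentric coordinates gives a commutative square, natural in $T\ne\emptyset$:
\[
\begin{CD}
\LL_B\times\Delta^T@>>>Y_\emptyset\\
@VVV@VVV\\
X_T@>>>Y_T.
\end{CD}
\]
Concatenation identifies $Y_\emptyset$ with $\LL_B$. The top map then becomes a monotone reparametrization, which is homotopic to the projection through maps that preserve length. So both horizontal maps are homotopy equivalences. By Step 1, the left map induces a quasi-isomorphism on $\operatorname{holim}_{T\ne\emptyset}C_*$.

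For a cosimplicial complex, this homotopy limit is the truncation of $\Tot$ to cosimplicial degrees at most $n$ \cite[Lemma 1.2.4.17]{Lu}. Thus the map in the proposition is a quasi-isomorphism on all sufficiently large truncations. These form towers of surjections, so it is a quasi-isomorphism on the limit.

For general $p$, replace loops by polygons in one factor at a time, keeping the other cosimplicial degrees fixed. The other factors are then passive parameters. The argument above applies unchanged, because it uses only an upper bound for the length and deformations that do not increase length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chen}]
The cosimplicial complex $C_*(\LL_B\times\Delta^\bullet)$ is levelwise quasi-isomorphic to a constant one. So its total complex is quasi-isomorphic to $C_*(\LL_B)$, via $\gamma\mapsto(\pm\gamma\times\Delta^k)_k$. Each $X_B(k)$ is a manifold, and all cosimplicial maps are smooth, so we may replace singular chains on it by currents. Proposition \ref{cube} now says that
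\begin{equation}\label{IB}
I:H_*(\LL_B)\xrightarrow{\ \cong\ }H_*\bigl(\Tot\DD(X_B(\bullet))\bigr).
\end{equation}
Take $B=\{\sum_ib_i<b\}$ and pass to the union over $b<a$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{The functor $F$}
Apply Theorem \ref{ww} to the functor $C$, using Proposition \ref{frob}. Define $\|x\|$ on $\Tot C([\bullet])$ by the formula \eqref{norm}, and let $F^a(p):=\{\|x\|<a\}$ and $F(p):=F^\infty(p)$.

We first prove (ii). It shows in particular that the subcomplexes $F(p)$ form a lax symmetric monoidal functor. The inequality for products follows from $\supp(z\times z')\subset\supp z\times\supp z'$.

Consider a cobordism $\Sigma':[k']\to[l]$ as in \eqref{strips}, and a point $y'\in\supp\Sigma'(x_{k'})$. By Lemma \ref{support}, there is $y\in\supp x_{k'}$ such that $(y,y')$ is constant on each component of $\Sigma'$. Label each component by this point of $M$.

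Now glue $\Sigma'$ to the annuli and walk around the output circles. We meet the vertices of the polygons $y'$ in their cyclic order. The label changes only when we cross an input arc, and then it moves along the corresponding side of $y$. Each input arc is crossed once. By the triangle inequality, $\per(y')\le\per(y)$. This proves (ii).

By Proposition \ref{local}, $\ev:\Tot C([\bullet];X_B(\bullet))\to\Tot\DD(X_B(\bullet))$ is a quasi-isomorphism for each $B$. Taking unions, we find that $\ev:F^a(p)\to D^a(p)$ is a quasi-isomorphism. Theorem \ref{chen} gives the isomorphisms in (i). Both $\ev$ and $I$ respect products of cycles, so the rest of (i) follows from the K\"unneth theorem.

\subsection{Comparison with Irie's operad}
Adjoin shifts of objects to $\bT$, and put $A:=\mathfrak o(\pt)^{-1}\otimes\pt$. By Section 5.2, $A$ is a commutative Frobenius algebra in $\bT$. By \eqref{one}, $\bT(\emptyset,A)$ is the de Rham algebra $\Omega(M)$. Define
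\[
\QQ_M(k):=\bT(A^{\otimes k},A).
\]
As the endomorphism operad of a symmetric Frobenius algebra, $\QQ_M$ is a cyclic operad with a multiplication and a unit.

Self-duality of $A$ identifies $\QQ_M(k)_*$ with $C([k])_{*+d}$. The cosimplicial maps and the rotations become pushforwards along the corresponding maps of polygons. The composition $z\circ_iz'$ joins the vertex $i$ of $z$ to the vertex $0$ of $z'$ by a $\delta$-edge and forgets both. By Lemma \ref{support} and the triangle inequality, the perimeter is subadditive under composition. The bounded part of the normalized total complex of $\QQ_M$ is $F(1)_{*+d}$.

Let $\KK_M(k)$ consist of the currents on $M^{[k]}$, with degrees shifted by $d$, that have the following property: for each $i\in[k]$, integration against forms in the other $k$ variables defines a continuous multilinear map to \emph{smooth} forms in $x_i$. By the Schwartz kernel theorem, the map for $i=0$ embeds $\KK_M(k)$ in $\Hom(\Omega(M)^{\otimes k},\Omega(M))$.

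Adjoints of a composite are composites of adjoints. So $\KK_M$ is a suboperad of the endomorphism operad of $\Omega(M)$, and it is cyclic. It contains the wedge product and the unit. The support of a composite of kernels lies in the composite of their supports, so $\KK_M$ is filtered by perimeter.

The functor $\bT(\emptyset,-)$ gives a morphism from $\QQ_M$ to this endomorphism operad. On kernels it is $\ev$, and by Lemma \ref{fubini} (ii) it lands in $\KK_M$. In particular, $h$ and $s$ act on each variable of $\KK_M(k)$ by operad composition. Applying $s$ to all variables turns any current into a smooth form. The proof of Proposition \ref{local} therefore shows that the elements of $\KK_M(k)$ supported in an open set $U$ map quasi-isomorphically to $\DD(U)$. Hence $\QQ_M\to\KK_M$ induces a filtered quasi-isomorphism on bounded total complexes.

Irie's morphism from $\OO_M$ to the endomorphism operad of $\Omega(M)$ \cite[Lemma 8.5]{Ir} pushes a de Rham chain forward along the evaluation at the marked points. Each single evaluation is a submersion, so this morphism lands in $\KK_M$. It commutes with rotations, and it respects the filtrations because perimeter is at most length.

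Fix $b<\infty$. In \cite[Sections 7.2 and 8.2]{Ir}, de Rham chains of marked loops of length less than $b$ are compared with chains on $\LL^b_1\times\Delta^k$ by a zig-zag of levelwise quasi-isomorphisms. All these maps commute with evaluation at the marked points. So the induced map from $H_*(\LL^b_1)$ to $H_*(\Tot\DD(X_{[0,b)}))$ is the iterated integral, as in the proof of \cite[Lemma 8.6]{Ir}. It is an isomorphism by \eqref{IB}. Taking the union over $b<a$ shows that $\OO_M\to\KK_M$ also induces a filtered quasi-isomorphism on bounded total complexes. The bounded part of Irie's complex is quasi-isomorphic to the whole, since $H_*(\LL)=\varinjlim_bH_*(\LL^b_1)$.

Finally, for the figure eight and the rotation, the formula of Theorem \ref{ww} gives the cup product and Connes' operator of the cyclic operad $\QQ_M$ \cite[Section 6.5]{WW}. By the morphisms just constructed and \cite[Theorem 3.1]{Ir}, these induce the Chas-Sullivan operations. This proves (iii).

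\subsection{The coproduct}
Regard $M^{[l+m+1]}$ as $M^{[l]}\times M^{[m]}$, the second polygon starting at $x_{l+1}$. There is only one placement for $\nu$, and
\[
(\nu x)_{l,m}=\pm\,\delta_{0,l+1}\,x_{l+m+1}.
\]

For $0<\ep<r$, let $F_\ep(2)\subset F(2)$ be the sum of two subcomplexes: the one where the first perimeter is bounded by a number less than $\ep$, and the one where the second is. Define $D_\ep(2)\subset D(2)$ in the same way. Loops of length less than $\ep$ deform onto constant loops, as in Step 1 of Section 6. By \eqref{IB}, Proposition \ref{local} and the Mayer-Vietoris sequence,
\begin{align*}
H_*(F(1)/F^\ep(1))&\cong H_*(\LL,M),\\
H_*(F(2)/F_\ep(2))&\cong H_*(\LL^{\times2},M\times\LL\cup\LL\times M),
\end{align*}
and similarly for $D$. Both faces of $\nu$ have an output circle without input arcs, so they take values in $F_\ep(2)$. By (ii), $\nu$ thus induces a chain map between these quotients. This is the map meant in (iv).

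Choose a small $\rho>0$ and a smooth family of maps $\varphi^\tau_x:M\to M$, for $x\in M$ and $\tau\in[0,1]$, as follows. Each $\varphi^\tau_x$ fixes $x$ and maps the $\rho$-ball around $x$ into itself. The map $\varphi^0_x$ is the identity, and $\varphi^1_x$ collapses this ball to $x$. Such a family is given by radial maps in normal coordinates. Let $L\ge1$ be a common Lipschitz constant, and assume $L\ep<r$.

Let $R^\tau$ apply $\varphi^\tau_{x_0}$ to all vertices of a pair of polygons. This is a bicosimplicial homotopy starting at the identity, and it multiplies each perimeter by at most $L$. Take $\chi$ in \eqref{cut} with support where the distance is less than $\rho$. For $g\in\{\delta,\theta',\chi P\}$, define
\[
\nu_g:F(1)/F^\ep(1)\to D(2)/D_{L\ep}(2),\qquad(\nu_gx)_{l,m}:=\pm R^1_*\ev\bigl(g_{0,l+1}\,x_{l+m+1}\bigr),
\]
with the same orientation signs as for $\nu$.

On the support of $g_{0,l+1}$, the map $R^1$ makes $x_0$ and $x_{l+1}$ equal. Hence it turns the cofaces $0,\dots,l$ of the long polygon into the cofaces of the first polygon, and the cofaces $l+1,\dots,l+m+1$ into those of the second. The only exceptions are the first coface when $l=0$ and the last coface when $m=0$. These contribute to $D_{L\ep}(2)$.

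It follows that $\nu_\delta$ and $\nu_{\theta'}$ are chain maps. By \eqref{cut}, $\nu_{\chi P}$ is a homotopy between them. Also $\nu_\delta$ is homotopic to $\ev\circ\nu$, by means of $R^\tau$. So it suffices to compute $\nu_{\theta'}$, which depends only on the current $\ev(x)$.

Apply it to $I(\gamma)$ for a smooth family $\gamma:N\to\LL$. Parametrize $\Delta^{l+m+1}$ by $[0,1]\times\Delta^l\times\Delta^m$, through
\[
(s,t,t')\mapsto\bigl(st,\ s,\ s+(1-s)t'\bigr).
\]
This is the subdivision that defines the signs of $\nu$. We see that $\nu_{\theta'}I(\gamma)$ is the iterated integral of the current $N\times[0,1]$, capped with $\theta'(\gamma_n(0),\gamma_n(s))$, under the map
\[
(n,s)\longmapsto\bigl(\varphi^1_{\gamma_n(0)}\circ\gamma_n|_{[0,s]},\ \varphi^1_{\gamma_n(0)}\circ\gamma_n|_{[s,1]}\bigr)\in\LL^{\times2}.
\]
This map is defined near the support of the capped current. The result is the coproduct described in Section 2.3, with $\varphi^\tau$ as the deformation. This proves (iv) and completes the proof of Theorem \ref{main}.\qed

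\section{Proof of Theorem \ref{charp}}

Let $\lambda:H_*(\LL;\kk)\to\kk[d]$ take a class to the coefficient of $[M]$ in its image under evaluation at the base point. It is multiplicative for the loop product. Since $\kk$ is a field, $\lambda$ defines a morphism $F(1)\to\kk[d]$ in the derived category.

The $n$-th tensor power preserves quasi-isomorphisms. So $\lambda$ gives morphisms $\lambda^{\otimes n}:F(n)\to\kk[d]^{\otimes n}$ in the derived category of representations of the symmetric group. The invariant cycle $c$ has degree $d(2-\ell)$, and it therefore defines a class
\[
w:=\lambda^{\otimes\ell}(c)\in H^{2d(\ell-1)}(\Z/\ell;\kk).
\]
The even degree part of $H^*(\Z/\ell;\kk)$ is a polynomial ring. We show that $w=0$, whereas $\lambda^{\otimes\ell}(c_M)\ne0$.

\textbf{Step 1.} Represent $\lambda$ by the Thom class $\alpha$ of a point of $M$. The class $\alpha^{\otimes\ell}$ is the equivariant Thom class of a fixed point of $M^\ell$, whose tangent space is $\R^d\oplus(W\otimes\R^d)$. Its restriction to the diagonal is $\pm\alpha\, e(W)^d$. At that point $e(W\otimes TM)$ restricts to $\pm e(W)^d$. Hence $\lambda^{\otimes\ell}(c_M)=\pm e(W)^{2d}$. This is nonzero, because $W$ is a sum of nontrivial irreducible representations of $\Z/\ell$.

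\textbf{Step 2.} Let $\mu\in\SD_d(\ell,1)$ be the $\ell$-fold product obtained by iterating the figure eight. Take $\ell$ copies of $c$, and let $(i,j)\in(\Z/\ell)^2$ denote the $j$-th output of the $i$-th copy. We compose $c^{\otimes\ell}$ with $\mu^{\otimes\ell}$ in two ways. In $X$, the $n$-th product receives the outputs $(i,n)$ for $i=0,\dots,\ell-1$, in this order. In $X'$, it receives the outputs $(i+n,n)$, in the same order.

Both $X$ and $X'$ are connected surfaces with no input and $\ell$ outputs, and they have the same Euler characteristic. Hence $X=\pm X'$ in $\SD_d(0,\ell)\otimes\kk$. This is where the compactification is used.

We compute the equivariant class $\lambda^{\otimes\ell}(X)$ from both descriptions. In the derived category we have $\lambda\circ\mu=\pm\lambda^{\otimes\ell}$, so equivariantly $\lambda^{\otimes\ell}\circ\mu^{\otimes\ell}=\pm\lambda^{\otimes\ell^2}$.

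For $X$, the cyclic permutation of the products corresponds to $(i,j)\mapsto(i,j+1)$. This preserves each copy of $c$, so $\lambda^{\otimes\ell}(X)=\pm w^\ell$.

For $X'$, it corresponds to $(i,j)\mapsto(i+1,j+1)$. Renumber the outputs of the $i$-th copy by $j-i$, which does not change $c$. The action then just permutes the $\ell$ copies. So $\lambda^{\otimes\ell}(X')$ is, up to sign, the equivariant $\ell$-th tensor power of the \emph{nonequivariant} morphism
\[
\kk[d(2-\ell)]\xrightarrow{\ c\ }F(\ell)\xrightarrow{\ \lambda^{\otimes\ell}\ }\kk[d\ell].
\]
This morphism is zero for degree reasons. Hence $w^\ell=0$, and so $w=0$.\qed

\end{document}
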